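\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cy}[1]{\langle #1\rangle}
\DeclareMathOperator{\MCG}{MCG}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\coker}{coker}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Sq}{Sq}
\DeclareMathOperator{\Sp}{Sp}
\newcommand{\Spin}{\mathrm{Spin}}
\newcommand{\BSO}{\mathrm{BSO}}
\newcommand{\BSpin}{\mathrm{BSpin}}

\begin{document}

\title{Mapping class groups of $1$-connected $5$-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

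\begin{abstract}
We compute the Torelli group of every closed simply-connected smooth $5$-manifold, and hence its mapping class group up to extension. This confirms a conjectured answer that was known in the absence of $2$- and $3$-torsion. The extension splits when the homology has no $2$-torsion, but not in general. As an application of the method, we classify knotted $4$-spheres in $S^6$ with knot group $\Z$.
\end{abstract}

\maketitle

\section{Introduction}

Smale \cite{Smale} and Barden \cite{Barden} classified closed simply-connected smooth $5$-manifolds $M$ by the group $H=H_2(M)$ and the second Stiefel--Whitney class $w\colon H\to\Z/2$. Barden also showed that the group $\MCG(M)$ of isotopy classes of orientation preserving diffeomorphisms surjects onto $\Aut(H,b,w)$, the group of automorphisms of $H$ preserving $w$ and the linking form $b$. The kernel is the \emph{Torelli group}. For $H$ with neither $2$- nor $3$-torsion it was studied by Fang \cite{Fang}, and Jin \cite{Jin} recently computed the mapping class groups of the spin manifolds with this property. The general case is recorded as an open problem in \cite{Crowley}, along with the conjecture that the Torelli group is the sixth bordism group of the normal $2$-type. We prove this conjecture and evaluate the group for all $M$.

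The answer is phrased in terms of cubic polynomials. Let $F$ be a finitely generated free abelian group with a homomorphism $w\colon F\to\Z/2$. Call $c\in F^*$ \emph{characteristic} if it reduces to $w$. Let $P(F,w)$ be the group of odd polynomials of degree at most $3$ on $F^*\otimes\Q$ that take integer values on characteristic covectors. This is a covariant functor of $(F,w)$. Given $(H,w)$, choose a presentation $0\to R\to F\to H\to0$ and put
\[
T(H,w)=\coker\big((d_0)_*-(d_1)_*\colon P(F\oplus R,w)\to P(F,w)\big),
\]
where $d_0(a,r)=a+r$ and $d_1(a,r)=a$. We will see that $T$ is a functor of $(H,w)$.

To list the cyclic summands of $T(H,w)$, fix a prime $p$ and write $\cy n=\Z_{(p)}/n$. Decompose $H\otimes\Z_{(p)}=\bigoplus_i\cy{n_i}$, where $n_1\mid n_2\mid\cdots$ and each $n_i$ is $0$ or a positive power of $p$. When $p=2$ and $w\neq0$, write instead $H\otimes\Z_{(2)}=\cy{2h}\oplus\bigoplus_i\cy{n_i}$ with $w$ vanishing on every $\cy{n_i}$, and set $h'=\lceil h/2\rceil$.

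\begin{thm}\label{main}
Let $M$ be a closed simply-connected smooth $5$-manifold. There is an exact sequence
\[
0\to T(H,w)\to\MCG(M)\to\Aut(H,b,w)\to1,
\]
in which conjugation induces the natural action on $T(H,w)$.
\begin{enumerate}
\item The group $T(H,w)\otimes\Z_{(p)}$ is the direct sum of one $\cy{n_i}$ for each triple $i<j<k$, of $\cy h\oplus\cy{h'}$ if $p=2$ and $w\ne0$, and of the following groups.
\[
\begin{array}{l|l|l}
&\text{for each }i&\text{for each }i<j\\ \hline
p\ge5&\cy{n_i}^2&\cy{n_i}^2\\
p=3&\cy{3n_i}\oplus\cy{n_i/3}&\cy{n_i}^2\\
p=2,\ w=0&\cy{n_i}\oplus\cy{n_i/2}&\cy{(2n_i,n_j)}\oplus\cy{n_i/2}\\
p=2,\ w\ne0&\cy{n_i}^2\oplus\cy{(n_i,h)}\oplus\cy{(n_i/2,h')}&\cy{(2n_i,n_j)}\oplus\cy{n_i}\oplus\cy{(n_i/2,h)}
\end{array}
\]
\item The extension class has order at most $2$. It vanishes if $H$ has no $2$-torsion. It is nonzero if $M$ is spin and $\Z/2$ is a direct summand of $H$.
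\item The mapping classes homotopic to the identity form the image of the map $\ell\colon H\to T(H,w)$ that sends $a$ to the linear polynomial $c\mapsto c(a)$. For $M$ spin, homotopy implies isotopy if and only if $12H=0$.
\end{enumerate}
\end{thm}

\begin{rmk}
By (1), the Torelli group is trivial only for $S^5$ and the Wu manifold $\mathrm{SU}(3)/\mathrm{SO}(3)$. For the spin manifold with $H=(\Z/2)^2$, the mapping class group is a nonsplit extension of $\mathrm{SL}_2(\Z/2)$ by $(\Z/2)^3$.
\end{rmk}

\begin{rmk}
We identify the whole of $\MCG(M)$ with a group of bordisms, defined in Section~\ref{sec:G}. This determines the extension in principle. When $H$ has $2$-torsion, however, we give neither an explicit cocycle nor a complete criterion for splitting.
\end{rmk}

Our strategy is the one used by Kreck \cite{Kreck01} and Goh \cite{Goh} for $h$-cobordisms between $4$-manifolds. Two $h$-cobordisms are compared by gluing them along their boundaries and passing to bordism over a normal type. The remaining surgery obstruction is then removed with a half-rank isotropic subgroup of the middle homology. In Goh's setting the glued manifold bounds as soon as the homological and spin invariants agree. One dimension higher it need not bound, and we show that its bordism class is a complete invariant, with every value attained.

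The use of mapping tori in this problem is due to Kreck--Su \cite{KS} and Jin \cite{Jin}. The sixth bordism groups in question also underlie Zhubr's classification of simply-connected $6$-manifolds \cite{Zhubr}, where they are described by characteristic invariants. We need them in functorial form, and we obtain this by resolving $H$ by free abelian groups in the manner of Dold--Puppe. Torsion then causes no difficulty, and the only geometric input is the torsion-free theory of Wall and Jupp.

The same method classifies \emph{simple $4$-knots}, that is, embeddings $S^4\hookrightarrow S^6$ whose complement has fundamental group $\Z$ (Theorem~\ref{knots}). These lie outside the range of the classifications of simple knots by Levine \cite{Levine} and Farber \cite{Farber}. Hillman--Kearton \cite{HK} reduced their classification to homotopy theory and found complete algebraic invariants in special cases, including the fibred torsion-free one.

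\subsection*{Organization}
Section~\ref{sec:inv} computes the bordism groups and defines the invariant. Section~\ref{sec:surg} contains the surgery theory. We prove surjectivity and injectivity of the invariant in Sections~\ref{sec:real} and~\ref{sec:uniq}, and complete the proof of Theorem~\ref{main} in Section~\ref{sec:proof}. Section~\ref{sec:knots} treats knots.

\subsection*{Conventions}
Manifolds are smooth, compact and oriented. We write $(m,n)$ for the greatest common divisor. To \emph{stabilize} a $6$-manifold is to take its connected sum with copies of $S^3\times S^3$.

\section{Invariants of diffeomorphisms}\label{sec:inv}

\subsection{The normal $2$-type}
Fix a fibration $\BSO\to K(\Z/2,2)$ representing $w_2$, and use the standard functorial simplicial model for $K(-,2)$. For an abelian group $H$ and $w\colon H\to\Z/2$, put
\[
B=B(H,w)=K(H,2)\times_{K(\Z/2,2)}\BSO .
\]
This is a functor from pairs $(H,w)$ to spaces over $\BSO$. Let $\Omega_q(H,w)$ be the bordism group of $q$-manifolds with a lift of the stable normal bundle to $B$. For $w=0$ it is $\Omega_q^{\Spin}(K(H,2))$.

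The space $B$ is simply connected, with $\pi_2(B)=H$ and $\pi_3(B)=0$. The homotopy fibre of $B\to\BSO$ has $\pi_1=\coker w$, $\pi_2=\ker w$, and no higher homotopy. Thus a $5$-manifold $M$ as in Theorem~\ref{main} has a $B$-structure $\nu$ inducing the identity on $H_2$, unique up to homotopy. The map $\nu$ is $3$-connected, so $B$ is the normal $2$-type of $M$. Homotopy classes of self-homotopies of the lift $\nu$ correspond to $\coker w$.

\subsection{Index polynomials}
Let $F$ be finitely generated and free. A closed $6$-dimensional $B(F,w)$-manifold $X$ comes with a map $F^*\to H^2(X)$, and we define
\[
\chi_X(c)=\tfrac1{48}\langle c^3-p_1(X)\,c,[X]\rangle .
\]
For characteristic $c$ this is the index of a $\Spin^c$ Dirac operator. Hence $\chi_X\in P(F,w)$.

\begin{lemma}\label{free}
For $q\le6$, the group $\Omega_q(F,w)$ is torsion-free, and is zero for odd $q$, apart from the summand $\Omega_q^{\Spin}$ when $w=0$. The map $X\mapsto\chi_X$ is a natural isomorphism $\Omega_6(F,w)\cong P(F,w)$.
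\end{lemma}

\begin{proof}
If $w\ne0$, then $B(F,w)\simeq\BSpin^c\times K(F',2)$ with $F'$ free. In degrees $0,\dots,7$, the groups $\Omega^{\Spin^c}_q$ are $\Z,0,\Z,0,\Z^2,0,\Z^2,0$. So the Atiyah--Hirzebruch spectral sequence collapses in this range, giving the first claim. For $w=0$, use induction on the rank and the splitting
\[
\Omega_q^{\Spin}(\mathbb{CP}^\infty\times Y)\cong\Omega_q^{\Spin}(Y)\oplus\Omega_{q-2}^{\Spin^c}(Y).
\]
See \cite{Stong} for these facts. As $\Omega_6^{\Spin}=0$, the group $\Omega_6(F,w)$ is torsion-free. It is rationally detected by the cubic form and $p_1$, so $\chi$ is injective.

Write an element of $P(F,w)$ as $(\mu(c,c,c)-p(c))/48$, with $\mu$ symmetric trilinear and $p$ linear. Its third differences in the directions $2x,2y,2z$ equal $\mu(x,y,z)$, so $\mu$ is integral. Comparing its values at a characteristic $c$ and at $c+2x$ shows that $p(2x)$ is even, so $p$ is integral. By the realization theorem of Wall and Jupp \cite{Wall66,Jupp}, integral $\mu$ and $p$ with $\mu(c,c,c)\equiv p(c)\bmod48$ for all characteristic $c$ are the cup form and Pontryagin class of a closed simply-connected smooth $6$-manifold with $H^2=F^*$ and $w_2=w$. Thus $\chi$ is onto.
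\end{proof}

We now allow torsion. Given a presentation $0\to R\to F\to H\to0$, let $F_\bullet$ be the nerve of the action of $R$ on $F$ by translation. This is a simplicial resolution of $H$ with $F_m=F\oplus R^m$, and $w$ pulls back to each $F_m$.

\begin{prop}\label{bordism}
For finitely generated $H$, there are natural isomorphisms
\[
\Omega_6(H,w)\cong T(H,w),\qquad \Omega_5(H,w)\cong\pi_1\big(\Omega_4(F_\bullet,w)\big).
\]
\end{prop}

\begin{proof}
The realization of $K(F_\bullet,2)$ is weakly equivalent to $K(H,2)$. Realization commutes with pullback along a fixed fibration and with forming Thom spectra. So there is a spectral sequence
\[
E^2_{m,q}=\pi_m\big(\Omega_q(F_\bullet,w)\big)\Longrightarrow\Omega_{m+q}(H,w).
\]
Fix $q\le6$, and let $N_m$ be the normalized chain groups of the $q$th row. Each $N_m$ is a direct summand of $\Omega_q(F_m,w)$. For $m\geq 1$ the constant summand $\Omega^{\Spin}_q$ does not contribute to $N_m$. By Lemma~\ref{free}, $N_m$ is therefore torsion-free for $m\ge1$, and is zero if in addition $q$ is odd.

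Rationally, $\Omega_q(F,w)$ is a sum of symmetric powers of $F\otimes\Q$ of degree at most $q/2$. This has two consequences. First, $N_m=0$ for $m>q/2$. Second, $E^2_{m,q}$ is a torsion group for $m\ge1$, because $F_\bullet\otimes\Q\to H\otimes\Q$ is a simplicial homotopy equivalence. For even $q>0$, the group $E^2_{q/2,q}$ is thus a torsion subgroup of the torsion-free group $N_{q/2}$, and it vanishes.

In the rows $q\le5$, the only group with $m\ge1$ that can be nonzero is now $E^2_{1,4}$. Also $E^2_{0,5}=0$. Hence $\Omega_5(H,w)=E^2_{1,4}$ and $\Omega_6(H,w)=E^2_{0,6}$. The latter is $T(H,w)$ by Lemma~\ref{free}.
\end{proof}

Let $L_n$ be the lens space $L(n,1)$, and let $z\in H^1(L_n;\Z/n)$ be a generator. Let $t_1,t_2$ be the standard basis of $H^1(T^2)$. Choose a spin structure on $L_n$, and give $T^2$ the spin structure of its Lie framing. The classes $x=t_1z$ and $y=t_2z$ make $X_n=T^2\times L_n$ into a $B((\Z/n)^2,0)$-manifold. Write $\eta$ for the circle with its nonbounding spin structure.

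\begin{lemma}\label{eta}
The group $\Omega_5((\Z/n)^2,0)$ is cyclic of order $n$, generated by $X_n$. For every finitely generated $H$, multiplication by $\eta$ vanishes on $\Omega_5(H,0)$.
\end{lemma}

\begin{proof}
The reduced part of $\Omega_4(F,0)$ is torsion-free, so it embeds in the group of even symmetric forms on $F^*$. Sending $aa'$ to $S^2\times S^2$, mapped by the pair $(a,a')$, identifies it with the symmetric square $S^2F$.

Write $H$ as a sum of cyclic groups $H_i$ and resolve each of them separately. Then $S^2F_\bullet$ is the sum of the $S^2F^i_\bullet$ and of the $F^i_\bullet\otimes F^j_\bullet$ for $i<j$. Suppose that $F^i=\Z a$ and that $R^i$ is generated by $r\mapsto na$. The normalized complex of $S^2F_\bullet^i$ has bases $\{a^2\}$, $\{ar,r^2\}$, $\{rr'\}$. Up to sign, its differentials are
\[
ar\mapsto na^2,\qquad r^2\mapsto n^2a^2,\qquad rr'\mapsto n\,ar-r^2 .
\]
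Its first homology vanishes, so Proposition~\ref{bordism} gives $\Omega_5(H,0)=\bigoplus_{i<j}\Tor(H_i,H_j)$.

It follows that $\Omega_5(H,0)$ is generated by images of the groups $\Omega_5((\Z/n)^2,0)\cong\Z/n$. With $\beta$ the Bockstein, the bordism invariant $\langle x\,\beta y,[X_n]\rangle\in\Z/n$ is a unit. So $X_n$ is a generator. Finally, $\Omega_4^{\Spin}(B\Z/n)\cong\Z$ is detected by the signature. Thus $L_n\times\eta$ bounds over $B\Z/n$, and $X_n\times\eta$ bounds as well.
\end{proof}

\subsection{The bordism invariant}\label{sec:G}
The group $\Aut(H,w)$ acts on $B$ over $\BSO$, and hence on $B$-manifolds.

\begin{defn}
Let $X$ be a closed $5$-dimensional $B$-manifold, and let $\Gamma_X\le\Aut(H,w)$ be the stabilizer of its bordism class. Define $G(X)$ to be the set of pairs $(\varphi,W)$, where $\varphi\in\Gamma_X$ and $W$ is a $B$-bordism from $\varphi X$ to $X$, taken up to bordism rel.\ boundary. It is a group under the product $(\varphi,W)(\psi,W')=(\varphi\psi,\varphi W'\cup W)$.
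\end{defn}

Sending $(1,W)$ to $W\cup-(X\times I)$ identifies the kernel of $G(X)\to\Gamma_X$, and gives an extension
\begin{equation}\label{ext}
0\to\Omega_6(H,w)\to G(X)\to\Gamma_X\to1
\end{equation}
with the natural action. A bordism from $X$ to $X'$ gives an isomorphism between the corresponding extensions. Over a common subgroup of the stabilizers, disjoint union corresponds to Baer sum. The extension for $X=\emptyset$ splits.

Let $f$ be an orientation preserving diffeomorphism of $M$. The structures $f^*\nu$ and $f_*\circ\nu$ are homotopic, and a homotopy makes the mapping cylinder $W_f$ into a $B$-bordism from $f_*M$ to $M$. If $w\ne0$, the homotopy is unique. If $w=0$, there are two choices. They differ by $[M\times\eta]$, which is zero by Lemma~\ref{eta}. We obtain a homomorphism
\[
\Phi\colon\MCG(M)\to G(M),\qquad f\mapsto(f_*,W_f).
\]
On the Torelli group, $\Phi$ records the bordism class of the mapping torus.

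\section{Surgery theory}\label{sec:surg}

\subsection{Modified surgery}
We use the following two results of Kreck.

\begin{thm}[{\cite[Proposition 4, Theorem 2, Corollary 3]{SAD}}]\label{kreck}
Let $B\to\BSO$ be a fibration, where $B$ is connected and has the homotopy type of a complex with finite $3$-skeleton.
\begin{enumerate}
\item Every $6$-dimensional $B$-manifold is bordant rel.\ boundary to one whose map to $B$ is $3$-connected.
\item Let $W,W'$ be two of the latter kind, with equal Euler characteristics and with the same $B$-manifold as boundary. If $W\cup-W'$ is nullbordant over $B$, then the identity of the boundary extends to a diffeomorphism $W\#k(S^3\times S^3)\to W'\#k(S^3\times S^3)$ for some $k$.
\end{enumerate}
\end{thm}

\subsection{Surgery on Lagrangians}
Let $Z$ be a connected $6$-manifold whose fundamental group $\pi$ is trivial or infinite cyclic; the second case is needed only in Section~\ref{sec:knots}. Put $\Lambda=\Z\pi$. Let $\rad$ be the radical of the intersection form $\lambda$ on $H_3(Z;\Lambda)$, and let $V=H_3(Z;\Lambda)/\rad$.

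\begin{defn}
We call $Z$ \emph{admissible} if $V$ is free and $\lambda$ is nonsingular on it. A \emph{Lagrangian} is a free half-rank direct summand of $V$ on which $\lambda$ vanishes. A \emph{Lagrangian system} $e$ is a collection of disjoint framed $3$-spheres in $Z$ that represent a basis of a Lagrangian. We write $Z_e$ for the result of surgery on $e$.
\end{defn}

For $\pi=1$, parts (1) and (2) below are the half-rank argument of \cite[Section 3.2]{Goh}, and part (3) is a form of the cancellation in \cite[Theorem 5]{SAD}.

\begin{prop}\label{lag}
Let $Z$ be admissible.
\begin{enumerate}
\item Some stabilization of $Z$ contains a Lagrangian system.
\item Surgery on a Lagrangian system preserves $\pi_1$ and $H_2(-;\Lambda)$, and replaces $H_3(-;\Lambda)$ by $\rad$. If $Z$ is a $B$-manifold and the fibre of $B\to\BSO$ has $\pi_3=0$, then $Z_e$ is $B$-bordant to $Z$ rel.\ boundary.
\item If $e$ and $e'$ are Lagrangian systems, then $Z_e\cong Z_{e'}$ rel.\ boundary.
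\end{enumerate}
\end{prop}

\begin{proof}
Every class in $H_3(Z;\Lambda)$ is spherical by the Hurewicz theorem. The self-intersection number $\mu(x)\in\Lambda/\{a+\bar a\}$ of an immersed sphere satisfies $\lambda(x,x)=\mu(x)-\overline{\mu(x)}$. As $\pi$ has no element of order two, $\lambda(x,x)=0$ forces $\mu(x)$ to be $0$ or $1$. The value $1$ is removed by adding a local double point. By the Whitney trick \cite[Theorem 5.2]{WallSCM}, a basis of any Lagrangian is therefore represented by disjoint embedded spheres. These can be framed because $\pi_2(\mathrm{SO}(3))=0$. So every Lagrangian has a system.

(1) For $\pi=1$, the lattice $V$ is symplectic and has a Lagrangian. Let $\pi=\cy t$, and stabilize once. The formula for $\lambda(x,x)$ shows that $\lambda$ has a quadratic refinement, which we may alter by any linear map $V\to\Z/2$. Choose one whose Arf invariant at $t=1$ is zero. This invariant detects $L_6(\Lambda)\cong\Z/2$ \cite{Shaneson}, so $V$ is stably hyperbolic.

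(2) Let $Z_0$ be the exterior of the $k$ spheres in $e$. Intersecting with them gives a surjection $H_3(Z;\Lambda)\to\Lambda^k$. Hence $H_2(Z_0;\Lambda)=H_2(Z;\Lambda)$ and $H_3(Z_0;\Lambda)=e^\perp$. Filling in $Z_0$ leaves $H_2$ unchanged and gives $H_3(Z_e;\Lambda)=e^\perp/e\cong\rad$. The fundamental group is unchanged by general position. The obstruction to extending the $B$-structure over the trace of the surgery lies in $\pi_3$ of the fibre.

(3) First suppose that the two Lagrangians are complementary. Attach $4$-handles to $Z\times[-1,1]$ along $e\times\{-1\}$ and $e'\times\{1\}$. This gives a cobordism rel.\ boundary from $Z_e$ to $Z_{e'}$ with $k$ handles of index $3$ and $k$ of index $4$. Their incidence matrix $\lambda(e_i,e'_j)$ is invertible. Since $\mathrm{Wh}(\pi)=0$, the cobordism is a product.

It remains to join any two Lagrangians by a chain in which consecutive terms are complementary. We may stabilize, adding $S^3\times\mathrm{pt}$ to both systems. Identify $V$ with the standard hyperbolic form in such a way that the first Lagrangian is the standard one, $L$. The second is then $gL$ for an isometry $g$ of $\lambda$. The isometries $g$ for which $gL$ can be stably joined to $L$ form a group $\mathcal G$. It contains the stabilizer of $L$ and the standard matrix exchanging $L$ with its complement. Hence it contains $\Sp_{2k}(\Z)$, which is generated by such matrices. This finishes the case $\pi=1$.

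For $\pi=\cy t$, multiply $g$ by an element of $\Sp_{2k}(\Z)$ so that it becomes the identity at $t=1$. Then $g$ preserves the standard quadratic refinement, because the discrepancy lies in $\Z/2$ and is detected at $t=1$. So $g$ defines an element of $L_7(\Lambda)$. By \cite[Chapter 6]{WallSCM}, this group is the stable unitary group modulo a subgroup generated by isometries preserving $L$ and the flip of one hyperbolic plane. That subgroup lies in $\mathcal G$. Moreover $L_7(\Lambda)\cong\Z/2$ is generated by $t\oplus1$ acting on two copies of the integral plane of Arf invariant one \cite{Shaneson,Ranicki}. This isometry preserves a Lagrangian of $\lambda$ defined over $\Z$, so it is conjugate under $\Sp_4(\Z)$ to one preserving $L$. Thus it lies in $\mathcal G$, and so does $g$.
\end{proof}

\section{Realizing invariants}\label{sec:real}

\begin{thm}\label{surj}
The homomorphism $\Phi\colon\MCG(M)\to G(M)$ is surjective.
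\end{thm}

\begin{proof}
Let $(\varphi,W)\in G(M)$, and call the two ends $M_0$ and $M_1$. By Theorem~\ref{kreck}(1), we may assume that $W\to B$ is $3$-connected. Then $W$ is simply connected, and both maps $H_2(M_i)\to H_2(W)$ are isomorphisms. So $H_j(W,M_i)=0$ for $j\le2$, and for $j\ge4$ by duality. The groups $H_3(W,M_0)$ and $H_3(W,M_1)$ are free and dual to each other, and $H_3(W)$ surjects onto both.

The intersection form on $H_3(W)$ is the pullback of this perfect pairing. Hence its radical is the kernel of either surjection, namely the image of $H_3(M_i)$. In particular $W$ is admissible. By Proposition~\ref{lag}(1) and (2), we may change $W$ by a $B$-bordism rel.\ boundary so that $H_3(M_i)\to H_3(W)$ is onto, while $\pi_1$ and $H_2$ are unchanged. All the groups $H_j(W,M_i)$ now vanish.

By the $h$-cobordism theorem, $W$ is the mapping cylinder of a diffeomorphism $f$. Its $B$-structure shows that $f_*=\varphi$, so $\Phi(f)=(\varphi,W)$.
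\end{proof}

\section{Uniqueness of diffeomorphisms}\label{sec:uniq}

\begin{thm}\label{inj}
The homomorphism $\Phi\colon\MCG(M)\to G(M)$ is injective.
\end{thm}

\begin{proof}
Suppose that $\Phi(f)=1$. The $h$-cobordisms $W_f$ and $M\times I$ have the same boundary, their maps to $B$ are $3$-connected, and their union is nullbordant. By Theorem~\ref{kreck}(2), they have a common stabilization $Z$ rel.\ boundary.

The intersection form of $M\times I$ vanishes, so $Z$ is admissible. The spheres $S^3\times\mathrm{pt}$ in the two descriptions of $Z$ form two Lagrangian systems. Surgery on them recovers $W_f$ and $M\times I$. Proposition~\ref{lag}(3) now gives $W_f\cong M\times I$ rel.\ boundary, so $f$ is pseudoisotopic to the identity. For simply-connected manifolds of dimension at least $5$, pseudoisotopy implies isotopy \cite{Cerf}.
\end{proof}

\section{Proof of the main theorem}\label{sec:proof}

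Theorems~\ref{surj} and~\ref{inj} give $\MCG(M)\cong G(M)$. Thus $\Gamma_M$ is the image of $\MCG(M)$ in $\Aut(H)$, which is $\Aut(H,b,w)$ by \cite[Theorem 2.2]{Barden}. The exact sequence of Theorem~\ref{main} follows from \eqref{ext} and Proposition~\ref{bordism}. We prove the three further statements in turn.

\subsection{The cyclic summands}
Choose a basis of $F$ on which $w$ is nonzero at most once. Write a characteristic covector as $(2x_1,2x_2,\dots)$ if $w=0$, and as $(c,2x_1,2x_2,\dots)$ with $c$ odd if $w\ne0$. Put
\[
\tau(x)=\frac{x^3-x}6,\quad \kappa=\frac{c^3-c}{24},\quad \rho(x)=\frac{x(c^2-1)}8,\quad \sigma(x)=\frac{x(xc-1)}2 .
\]
Setting variables $x_i$ equal to zero gives commuting projections of $P(F,w)$. They split it according to which $x_i$ occur in a monomial. For $w\ne0$, the summands are:
\begin{itemize}
\item no variable: the lattice with basis $c,\kappa$;
\item one variable $x$: the lattice with basis $x,\tau(x),\rho(x),\sigma(x)$;
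\item two variables $x,y$: the polynomials $xy(\alpha c+\beta x+\gamma y)/2$, for integers $\alpha,\beta,\gamma$ with even sum;
\item three variables $x,y,z$: the multiples of $xyz$.
\end{itemize}
Indeed, these polynomials are integer-valued. Conversely, integrality of third differences constrains the cubic coefficients, and evaluating at $c\in\{1,3\}$ and $x,y=\pm1$ gives the remaining conditions. For $w=0$ the list is the same with all polynomials involving $c$ omitted.

\begin{proof}[Proof of Theorem~\ref{main}(1)]
We work over $\Z_{(p)}$. By Proposition~\ref{bordism}, we may discard the torsion of $H$ prime to $p$. For odd $p$ we may also assume $w=0$, since $B(H,w)\to K(H,2)\times\BSO$ is an equivalence after inverting $2$.

Use the diagonal presentation of $H$. Then $P(F\oplus R,w)$ has extra variables $u_i$, together with $u_0$ if $w\ne0$. The relations of $T(H,w)$ come from the polynomials in the list that involve some $u_i$, by the substitutions
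\[
u_i=n_ix_i,\qquad u_0=hc .
\]
They respect the splitting by the set of indices $i\ge1$ that occur. For three indices $i<j<k$, we get $\cy{n_i}$ at once. Below we write $x,u,n$ for $x_i,u_i,n_i$, and $y,v,n'$ for $x_j,u_j,n_j$.

\emph{One index, $w=0$.} The relations come from $u$, $\tau(u)$, $x^2u$ and $xu(x+u)/2$. With $\tau=\tau(x)$ and $x^3=6\tau+x$, they are
\[
nx,\qquad n^3\tau+\tfrac{n^3-n}6x,\qquad nx^3,\qquad \tfrac{n(n+1)}2x^3 .
\]
For $p\ge5$ they reduce to $nx=n\tau=0$. For $p=3$ they reduce to $3n\tau=\frac n3x=0$. For $p=2$, modulo $nx$, the second and fourth give $n^3\tau=\frac n2x=-3n\tau$. So they reduce to $n\tau=\frac n2x=0$.

\emph{Two indices, $w=0$.} Record $xy(\beta x+\gamma y)/2$ as $(\beta,\gamma)$. The pairs of variables $\{u,y\}$ and $\{x,v\}$ give the relations $(n^2\beta,n\gamma)$ and $(n'\beta,n'^2\gamma)$, for $\beta+\gamma$ even. The monomials $xuy$ and $xyv$ give $(2n,0)$ and $(0,2n')$. The remaining relations follow from these. For odd $p$ the quotient is $\cy n^2$. For $p=2$ the relations are generated by $((2n,n'),0)$ and $(0,n)$. The quotient is $\cy{(2n,n')}\oplus\cy{n/2}$, with generators $(1,1)$ and $(0,2)$.

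From now on $p=2$ and $w\ne0$.

\emph{No index.} The polynomials $u_0$, $\rho(u_0)$, $\tau(u_0)$, $\sigma(u_0)$ give
\[
hc,\qquad 3h\kappa,\qquad 4h^3\kappa+\tfrac{h^3-h}6c,\qquad 12h^2\kappa+\tfr{h^2-h}{2}c .
\]
These reduce to $h\kappa=h'c=0$.

\emph{One index.} The four relations from the spin case still give $n\tau=\frac n2x=0$. The polynomials $\rho(u)$ and $xu(c+x)/2$ give $n\rho=0$ and $n(\sigma+3\tau+x)=0$. The other relations involving $u$ follow from these. Put
\[
x'=xc^2=8\rho+x,\qquad \sigma'=\tfrac12(xc^2+x^2c)=4\rho+\sigma+x .
\]
The pair $\{u_0,x\}$, with $(\alpha,\beta,\gamma)=(1,0,1),(1,1,0),(2,0,0)$, gives $h\sigma'$, $\frac{h(h+1)}2x'$ and $hx'$. So the basis elements $\tau,\rho,\sigma',x'$ generate cyclic summands of orders $n$, $n$, $(n,h)$ and $(n/2,h')$.

\emph{Two indices.} Record a polynomial as $(\alpha,\beta,\gamma)$. The pairs $\{u,y\}$ and $\{x,v\}$ give $n(\alpha,n\beta,\gamma)$ and $n'(\alpha,\beta,n'\gamma)$. The monomials $xuy$, $xyv$ and $u_0xy$ give $(0,2n,0)$, $(0,0,2n')$ and $(2h,0,0)$. The rest follow from these. The relations are thus generated by $((n,2h),0,0)$, $(0,(2n,n'),0)$ and $(0,0,n)$. The elements $(1,1,0)$, $(1,0,1)$ and $(2,0,0)$ then generate cyclic summands of orders $(2n,n')$, $n$ and $(n/2,h)$.
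\end{proof}

\subsection{The extension}

\begin{proof}[Proof of Theorem~\ref{main}(2)]
The central element $-1\in\Aut(H,b,w)$ acts by $-1$ on $T(H,w)$, because our polynomials are odd. A central element acts trivially on group cohomology. So $2$ annihilates the extension class.

Suppose that $H=F\oplus H'$, with $F$ free and $H'$ of odd order. Then $B(F,w)\to B(H,w)$ is a $2$-local equivalence, so $[M]$ has odd order by Lemma~\ref{free}. The class of \eqref{ext} is additive in $[X]$. It therefore has odd order as well, and is zero.

Now suppose that $M$ is spin and that $\Z/2$ is a summand of $H$. By \cite{Smale}, $M$ has a connected summand with second homology $(\Z/2)^2$. Let $\omega\in\Aut(H,b,w)$ exchange the two generators of this group and fix the homology of the other summand. Projection onto $(\Z/2)^2$ commutes with $\omega$. It sends $[M]$ to a nonzero class, since the linking form is nonzero, and this class is $[X_2]$ by Lemma~\ref{eta}. It suffices to show that $\omega$ has no lift of order two in $G(X_2)$.

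Let $x,y$ be the two mod $2$ classes on a $6$-dimensional $B((\Z/2)^2,0)$-manifold, and let $\theta$ be the characteristic number $x^2y$. The manifold is spin, so
\[
0=\Sq^2(xy)=x^2y+xy^2+\Sq^1(x\Sq^1y)=x^2y+xy^2 .
\]
Thus $\theta$ is $\omega$-invariant. If $g$ is a lift of $\omega$ and $a\in\Omega_6((\Z/2)^2,0)$, then $(ga)^2=g^2+\omega a+a$. So $\theta(g^2)$ does not depend on the lift.

The quarter turn of $T^2$ preserves its spin structure and exchanges $t_1$ and $t_2$ modulo $2$. Its mapping cylinder, multiplied by $L_2=\mathbb{RP}^3$, gives a lift $g$. The element $g^2$ is represented by $Y\times\mathbb{RP}^3$, where $Y$ is the mapping torus of $-\mathrm{id}_{T^2}$. Here $x=t_1z$ and $y=t_2z$, for extensions of the $t_i$ over $Y$. Let $s\in H^1(Y;\Z/2)$ come from the base circle. The classes $t_1$ and $s$ are pulled back from a Klein bottle, on which $t_1^2=st_1$. Hence
\[
\theta(g^2)=\langle t_1^2t_2z^3,[Y\times\mathbb{RP}^3]\rangle=\langle st_1t_2,[Y]\rangle=1 . \qedhere
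\]
\end{proof}

\subsection{Homotopy and isotopy}

\begin{proof}[Proof of Theorem~\ref{main}(3)]
A homotopy from $f$ to the identity defines an element of the structure set of $M\times I$ rel.\ boundary. By the $h$-cobordism theorem, every element arises in this way. Let $\mathcal N=[(M\times I)/\partial,G/O]$ be the group of normal invariants. Since $w_2$ is defined for spherical fibrations, the domain $W$ of a normal map inherits a $B$-structure. So $W\mapsto[W\cup-(M\times I)]$ is a homomorphism $\Psi\colon\mathcal N\to\Omega_6(H,w)$. On the structure set it agrees with $\Phi$ up to sign.

In degrees at most $6$, the nonzero homotopy groups of $G/O$ are $\pi_2=\Z/2$, $\pi_4=\Z$ and $\pi_6=\Z/2$. Also $H^1(M;\Z/2)=0$. So $\mathcal N$ is generated by the Kervaire problem $S^3\times S^3\to S^6$, inserted in a ball, and by lifts of the classes in $H^4(M\times I,\partial)\cong H$. The Kervaire problem has nonzero surgery obstruction in $L_6(\Z)=\Z/2$, and is killed by $\Psi$ because $\Omega_6^{\Spin}=0$. By the surgery exact sequence, the mapping classes homotopic to the identity are therefore exactly $\Psi(\mathcal N)$.

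Represent $a\in H$ by an embedded $2$-sphere in $M\times(0,1)$ with tubular neighbourhood $D$. The Thom space $D/\partial D$ has one $4$-cell and one $6$-cell, and $\pi_5(G/O)=0$. So a generator of $\pi_4(G/O)$ extends to a normal map $D'\to D$ rel.\ boundary, which gives a lift of $\pm a$. Its value under $\Psi$ is the image of $[D'\cup-D]\in\Omega_6(\Z,w(a))$ under the map $1\mapsto a$.

The degree two class $\xi$ on $D'\cup-D$ is pulled back from $S^2$, so $\xi^3=0$. A generator of $\pi_4(G/O)$ has $p_1=\pm48$, and the double of $D$ bounds over $S^2$. Thus $p_1\xi=\pm48$, and the index polynomial is $c\mapsto\pm c$. This proves that $\Psi(\mathcal N)=\ell(H)$.

If $w=0$, then $\ell$ sends the $i$th generator to $2x_i$. In the proof of (1), we found that $x_i$ has order $n_i/(n_i,6)$, or infinite order if $n_i=0$. So $\ker\ell$ is the subgroup of elements annihilated by $12$.
\end{proof}

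\section{Simple $4$-knots}\label{sec:knots}

Let $\Lambda=\Z[t^{\pm1}]$. The second homotopy group of the exterior $E$ of a simple $4$-knot $k$ is a \emph{knot module}: a finitely generated $\Lambda$-module $A$ on which $t-1$ is bijective. Let $P_A$ be the mapping torus of $t$ acting on $K(A,2)$.

The closed manifold $\widehat E=E\cup(D^5\times S^1)$ inherits a spin structure from $S^6$. Since $\Z$ has cohomological dimension one, an isomorphism $\pi_2(E)\cong A$ determines a map $\widehat E\to P_A$ up to homotopy. We obtain a class $\xi(k)\in\Omega_6^{\Spin}(P_A)$, well defined up to $\Aut_\Lambda(A)$.

Let $T(A)$ be the colimit of $T(H,0)$ over the finitely generated subgroups $H\subset A$. By Proposition~\ref{bordism}, the Wang sequence takes the form
\[
0\to T(A)/(t-1)T(A)\to\Omega_6^{\Spin}(P_A)\to\Omega_5(A,0)^{t}\to0 .
\]

\begin{thm}\label{knots}
Let $A$ be a knot module. The invariant $\xi$ is a bijection from the isotopy classes of simple $4$-knots with module isomorphic to $A$ to the $\Aut_\Lambda(A)$-orbits of those classes $\xi\in\Omega_6^{\Spin}(P_A)$ for which the cap product
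\[
\xi\cap-\colon H^4(P_A;\Lambda)\to H_2(P_A;\Lambda)=A
\]
is injective. If $A$ has no $\Z$-torsion, these isotopy classes correspond to the $\Aut_\Lambda(A)$-orbits in $T(A)/(t-1)T(A)$.
\end{thm}

\begin{proof}
We use $B=P_A\times\BSpin$. It has finite $3$-skeleton because $A$ is finitely presented, and the fibre of $B\to\BSO$ has $\pi_3=0$.

\emph{Injectivity.} Suppose that $\xi(k)=\xi(k')$. The exteriors $E$ and $E'$ map to $B$ by $3$-connected maps. Their union along $S^4\times S^1$ is bordant to $\widehat E\sqcup-\widehat E'$, and so is nullbordant. By Theorem~\ref{kreck}(2), they have a common stabilization rel.\ boundary. It is admissible because $H_3(E;\Lambda)$ is a torsion module. As in Theorem~\ref{inj}, Proposition~\ref{lag}(3) gives $E\cong E'$ rel.\ boundary. Hence an orientation preserving diffeomorphism of $S^6$ carries $k$ to $k'$. After changing it in a ball disjoint from $k'$, we may assume that it is isotopic to the identity.

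\emph{The cap product condition.} Represent a class $\xi$ by a closed manifold $Y$ with $Y\to B$ $3$-connected. We have $H_3(K(A,2))=0$, and $H_4(K(A,2))$ is $\Lambda$-torsion because $A\otimes\Q$ is finite dimensional. The universal coefficient spectral sequence therefore gives $H^4(P_A;\Lambda)=\Ext^2_\Lambda(A,\Lambda)$. For $Y$ it gives an exact sequence
\[
0\to\Ext^1_\Lambda(A,\Lambda)\to H^3(Y;\Lambda)\to\Hom_\Lambda(H_3(Y;\Lambda),\Lambda)\to\Ext^2_\Lambda(A,\Lambda)\to H^4(Y;\Lambda).
\]
Under Poincar\'e duality, the second map is the adjoint of the intersection form and the last is $\xi\cap-$. For $Y=\widehat E$ the $\Hom$ group vanishes, so $\xi(k)$ satisfies the condition.

\emph{Surjectivity.} Suppose that $\xi\cap-$ is injective. Then the adjoint is onto, and its kernel $\rad$ is the conjugate of $\Ext^1_\Lambda(A,\Lambda)$. The dual of a finitely generated $\Lambda$-module is projective, since $\Lambda$ has global dimension $2$, and projective $\Lambda$-modules are free. So $Y$ is admissible.

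By Proposition~\ref{lag}(1) and (2), we may assume that $H_3(Y;\Lambda)=\rad$. Now $t-1$ is bijective on $H_2(Y;\Lambda)$ and $H_3(Y;\Lambda)$, while $H_4(Y;\Lambda)\cong H^2(Y;\Lambda)=0$. Hence $Y$ has the homology of $S^1\times S^5$. Perform surgery on a generator of $\pi_1(Y)$, with the framing for which the spin structure extends. The result is a homotopy $6$-sphere, and hence is $S^6$. The belt sphere is a simple $4$-knot with invariant $\xi$.

Finally, suppose that $A$ has no $\Z$-torsion. Then $\Omega_5(A,0)=0$ by Lemma~\ref{free}. Also $A$ has no nonzero finite submodule, so it has projective dimension at most one and $\Ext^2_\Lambda(A,\Lambda)=0$. The last statement follows.
\end{proof}

For example, let $A=\Lambda/(t-2)=\Z[\frac12]$. On $P(\Z,0)$, multiplication by $2$ acts by $x\mapsto2x$ and $\tau\mapsto8\tau+x$. So $T(A)/(t-1)T(A)\cong\Z/7$, on which $\Aut_\Lambda(A)=\{\pm t^m\}$ acts by $\pm1$. There are exactly four simple $4$-knots with this module.

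\end{document}
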